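\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{\hspace*{-4pt}}

\newcommand{\RR}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fd}{\mathfrak d}
\newcommand{\one}{\mathbf 1}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ha}{\hat a}
\newcommand{\Hf}{H_{\rm f}}
\newcommand{\Pf}{P_{\rm f}}
\newcommand{\Hr}{H_{\rm r}}
\newcommand{\Prad}{P_{\rm r}}
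\newcommand{\He}{H_{\rm e}}
\newcommand{\Pe}{P_{\rm e}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{\Large\bf Infraparticles in a Light Cone:\\
Radiation, Clouds and Asymptotic Completeness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
Asymptotic completeness of Compton scattering is proved for a spinless non-relativistic electron interacting with massless photons, without any infrared cutoff or regularization. The result covers the standard model of non-relativistic Quantum Electrodynamics and Nelson's model. It holds up to any given energy below the Cherenkov threshold if the coupling is sufficiently weak. At large positive and negative times, every state in this range consists of one electron and of free photons in the coherent representation which Bloch and Nordsieck associated with its velocity. All such configurations occur, there are no further degrees of freedom, and the scattering matrix is unitary. The proof rests on the proposal of Buchholz and Roberts to consider states only in a forward light cone. It shows that the excess energy remaining in a cone with apex at time $T$ decreases almost like $1/T$, and it requires no uniform bound on the number of photons.
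\end{abstract}

\section{Introduction}

The scattering of photons by a freely moving electron is well understood as long as the electron does not interact with photons of arbitrarily low energy. In a model with such an infrared cutoff, Fr\"ohlich, Griesemer and Schlein \cite{FGS} proved asymptotic completeness at weak coupling. Every state whose energy keeps the electron below one third of the speed of light is a superposition of states of one dressed electron and finitely many free photons. Without the cutoff this description fails. The electron is then an infraparticle, accompanied by infinitely many soft photons in a coherent configuration fixed by its velocity \cite{BN,FMS}. Following a programme of Fr\"ohlich \cite{Fr}, scattering states of this kind were constructed by Pizzo \cite{Pi2} for Nelson's model and by Chen, Fr\"ohlich and Pizzo \cite{CFP} for non-relativistic Quantum Electrodynamics, cf.\ also \cite{BDG}. Whether \emph{every} state is of this kind has remained open. Local decay is known \cite{CFFS}, but the removal of the infrared cutoff from the completeness proof, left as a problem in \cite{FGS}, has to our knowledge not been achieved.

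The reason lies in the role played by the number of photons. Proofs of completeness usually proceed by induction on this number \cite{DG1,FGS} or require a bound on it which is uniform in time. Such a bound holds for the weakly coupled spin--boson model with an infrared regular interaction \cite{DGK}, and it is a hypothesis in the work \cite{FS} on bound electrons. Partial results for confined particles which dispense with it are found in \cite{Ge,DG2}. For a free electron one cannot hope for this bound, since any change of velocity produces infinitely many photons. There are also no states of the electron alone from which an induction could start.

Buchholz and Roberts \cite{BR} met a similar obstacle in the theory of superselection sectors. They overcame it by restricting all states to a forward light cone. By the Huygens principle, radiation which left before the apex never enters the cone. A state in the cone can therefore be given many different prehistories, among them one without radiation, and it has an energy content of its own to which the earlier radiation does not contribute. This point of view has been applied to the construction of scattering states \cite{AD} and to velocity superselection \cite{CD}.

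Here we turn it into a tool for proving completeness. We place the apex of the cone at a late time $T$. We then replace the given state by one which agrees with it in the cone, but whose prehistory contains almost no radiated energy. The distance of the new state from the mass shell measures what remains to be radiated, and this quantity is insensitive to the number of soft photons. Three problems have to be solved in order to exploit it.

\smallskip\noindent
(a) \ One must show that the energy in the cone decays. In a state whose energy exceeds the mass shell by $\sigma$, the excess is carried by photons of frequency at most of order $\sigma$. These photons are either leaving the electron or approaching it. In a late light cone almost none are approaching, so all but a small fraction of the excess escapes within a time comparable to $T$. Applying this argument to the states with modified prehistory at a geometric sequence of times, we find that the excess decays almost like $1/T$.

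\smallskip\noindent
(b) \ One must identify the infrared cloud. The rate of decay implies that photons of frequency $\om$ are emitted before a time only slightly larger than $1/\om$. On this time scale the modified state is so close to the mass shell that its electron moves uniformly. The soft radiation can then be computed as in the classical theory, with errors which are summable over all dyadic scales of frequency.

\smallskip\noindent
(c) \ One must show that what remains after all radiation has been removed is a single particle. Its asymptotic momentum could a priori have singular spectrum, omit some values or be degenerate. We exclude these possibilities by comparing it with the total momentum of the modified states.

\smallskip
The outcome is Theorem~\ref{main}. It removes the infrared cutoff from the completeness theorem of \cite{FGS}, includes the minimal coupling to the electromagnetic field, and admits any speed below that of light. The existence of the scattering states is obtained along the way, so the constructions of \cite{Pi2,CFP} are not used.

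Several of our tools are taken from earlier work. The splitting of the photon modes according to frequency and the induction on the spectral gap are due to Pizzo \cite{Pi1}. The treatment of asymptotic Weyl operators and the splitting of Fock space by second quantized isometries follow Derezi\'nski and G\'erard \cite{DG1,DG2}. The decomposition into incoming and outgoing waves is that of Lax and Phillips \cite{LP}, used in the manner of Enss \cite{En}. The idea of discarding radiation which has already left a moving particle appears, for a classical model, in \cite{KS}.

The model and the theorem are stated in Sect.~2. Section~3 supplies the information needed about the mass shell, and Sect.~4 deals with the asymptotic radiation field. Problems (a), (b) and (c) are solved in Sects.~5, 6 and 7. After some concluding remarks, an appendix provides the estimates \ref{A1} to \ref{A5} used in the text.

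\section{Electron, photons and asymptotic states}

The mass of the electron and the speed of light are set equal to $1$. We write photon momenta as $k=\om n$ with $\om=|k|$. A polarization index, taking at most two values, is absorbed into $n$, and $\int dk=\int\om^2d\om\,dn$ includes the sum over it. Let $\cF$ be the symmetric Fock space over $\fh=L^2(dk)$, with vacuum $\Omega$, energy $\Hf$ and momentum $\Pf$. We put $\phi(h)=a(h)+a^*(h)$ and $W(h)=e^{i\phi(h)}$. The coupling functions are
\[
g(k)=\lambda\,\om^{-1/2}\xi(\om)\,e_0,\qquad G(k)=\lambda\,\om^{-1/2}\xi(\om)\,e(n).
\]
Here $\lambda>0$ is the coupling constant and $e_0\in\{0,1\}$. The vectors $e(n)\in\RR^3$ are measurable in $n$, with $|e(n)|\le1$ and $n\cdot e(n)=0$. The ultraviolet cutoff $\xi\in C^\infty([0,\infty))$ is real and vanishes for $\om\ge\Lambda$. The case of interest is $\xi(0)\neq0$. On $\cH=L^2(\RR^3_x;\cF)$ we consider
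\begin{equation}
H=\tfrac12\pi^2+\Hf-\phi(e^{-ikx}g)+\|\om^{-1/2}g\|^2,\qquad \pi=-i\nabla_x-\phi(e^{-ikx}G).
\end{equation}
If $e_0=0$ and $e(n)$ are the two polarization vectors, this is the standard model of non-relativistic Quantum Electrodynamics. If $e_0=1$ and $e=0$, it is Nelson's model. The additive constant ensures that $H\ge\frac12\pi^2$. For small $\lambda$ the Kato--Rellich theorem shows that $H$ is selfadjoint on the domain of $-\Delta+\Hf$, with equivalent graph norm.

The Hamiltonian commutes with the total momentum $P=-i\nabla_x+\Pf$. We denote by $U(z)$, $z\in\RR^4$, the translations generated by $H$ and $P$. In the usual fibre representation $\cH\cong L^2(\RR^3_P;\cF)$ one has $x=i\nabla_P$ and
\[
H(P)=\tfrac12\pi(P)^2+\Hf-\phi(g)+\|\om^{-1/2}g\|^2,\qquad \pi(P)=P-\Pf-\phi(G).
\]
The annihilation operator in the fibres corresponds to $e^{ikx}a(k)$. We put
\[
E(P)=\inf\operatorname{sp}H(P),\qquad K=H-E(P)\ge0,
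\]
and call $K$ the excess energy. The position and velocity at time $t$ are $x(t)=e^{itH}xe^{-itH}$ and $\pi(t)=e^{itH}\pi e^{-itH}$. The radiation is described by
\[
W_t(h)=e^{itH}W(e^{-i\om t}h)e^{-itH},\qquad h\in\fd.
\]
The space $\fd\subset\fh$ consists of the functions which vanish for $\om$ outside some compact subset of $(0,\infty)$ and have bounded derivatives of all orders with respect to $\om$.

A free electron reaches the speed of light at the energy $\frac12$. Given $\Sigma<\frac12$, let $B=\{p:E(p)<\Sigma\}$. With $v=\nabla E$, the cloud of Bloch and Nordsieck is
\begin{equation}
f_p(k)=\frac{g(k)+G(k)\cdot v(p)}{\om-k\cdot v(p)},\qquad p\in B.
\end{equation}
In general it is not square integrable at $k=0$. On $L^2(B;\cF)$ we define the asymptotic energy and momentum by
\[
(H_{\rm as},P_{\rm as})=(E(p),p)+\int(\om,k)\,\big(a(k)-f_p(k)\big)^*\big(a(k)-f_p(k)\big)\,dk .
\]
The integral is understood as the limit, for $\sigma\to0$, of the commuting selfadjoint operators obtained by integrating over $\om>\sigma$.

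\begin{theorem}\label{main}
Let $0<\Sigma<\frac12$. There is a $\lambda_0>0$, depending only on $\Sigma$ and $\xi$, such that the following holds for $\lambda\le\lambda_0$. The function $E$ is continuously differentiable on $B$ with $\sup_B|v|<1$, and there are isometries $J_\pm:L^2(B;\cF)\to\cH$ with the following properties, where the limits are strong limits for $t\to\pm\infty$.
\begin{enumerate}
\item[(i)] $\lim W_t(h)J_\pm=J_\pm\,e^{-2i\operatorname{Re}\la h,f_p\ra}\,W(h)$ for $h\in\fd$.
\item[(ii)] $\lim F(x(t)/t)J_\pm=J_\pm\,F(v(p))$ for $F\in C_0(\RR^3)$.
\item[(iii)] $J_\pm$ intertwines $(H_{\rm as},P_{\rm as})$ with $(H,P)$.
\item[(iv)] The range of $J_\pm$ contains $\one(H<\Sigma)\cH$.
\end{enumerate}
In particular, the scattering matrix $J_+^*J_-$ is unitary on the spectral subspace $H_{\rm as}<\Sigma$.
\end{theorem}

Part (iv) is asymptotic completeness. It suffices to construct $J_+$. Indeed, complex conjugation combined with $k\mapsto-k$ reverses the time and leads to the model with $e(n)$ replaced by $-e(-n)$, which is of the same type.

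For the proof we fix numbers $\Sigma_*,\beta$ with $\Sigma<\Sigma_*<\beta^2/2<\frac12$ and put
\[
b=(1-\beta)/4,\qquad \cH_*=\one(H<\Sigma_*)\cH .
\]
We also fix a function $\chi\in C_c^\infty((-1,\beta^2/2))$, $0\le\chi\le1$, which equals $1$ near $[0,\Sigma_*]$. Constants $C$ depend only on these data, on $\xi$ and on fixed auxiliary cutoff functions. The coupling is always assumed to be small in comparison with them.

\section{Mass shell}

In this section we work in a fixed fibre. For $\rho\ge0$ let $\cF_{>\rho}$ be the Fock space over the space $\fh_{>\rho}$ of modes with $\om>\rho$. Let $H_\rho(P)$ and $\pi_\rho(P)$ be the operators on $\cF_{>\rho}$ obtained by retaining only these modes, the additive constant being unchanged. We put $E_\rho=\inf\operatorname{sp}H_\rho$ and $K_\rho=H_\rho-E_\rho$.

For $0\le\rho'<\rho$ we have $\cF_{>\rho'}=\cF_{>\rho}\otimes\cF_{(\rho',\rho]}$. Let $S$ and $Q$ be the energy and the momentum of the second factor, so that $|Q|\le S$, and let $g_<,G_<$ be its coupling functions. We compare $H_{\rho'}(P)$ with
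\[
H^\circ=H_\rho(P-Q)+S,
\]
and write $K^\circ=H^\circ-E_\rho(P)$ and $\pi^\circ=\pi_\rho(P-Q)$. The difference of the two Hamiltonians is $-\pi^\circ\cdot\phi(G_<)+\frac12\phi(G_<)^2-\phi(g_<)$. By transversality, $\pi^\circ\cdot a(G_<)=a(G_<)\cdot\pi^\circ$. Using $\|a(G_<)\vp\|\le\|\om^{-1/2}G_<\|\,\|S^{1/2}\vp\|$, the same bound for $g_<$, and $(\pi^\circ)^2\le2H^\circ$, we obtain the form inequality
\begin{equation}\label{split}
\pm\big(H_{\rho'}(P)-H^\circ\big)\le C\lambda\,\big(S+\min(\rho,\Lambda)\,(H^\circ+1)\big).
\end{equation}
It holds for all $P$, and also for $\rho=\infty$, where $H^\circ$ contains no interaction.

\begin{lemma}\label{gap}
Let $|P|\le\beta+b$.
\begin{enumerate}
\item[(i)] For $\rho\ge0$ the function $p\mapsto E_\rho(p)-p^2/2$ has Lipschitz constant $C\lambda$ on $|p|\le\beta+2b$, and $E_\rho(P-q)\ge E_\rho(P)-(1-2b)|q|$ for all $q\in\RR^3$.
\item[(ii)] $K^\circ\ge2bS$ and $\pm(K_{\rho'}(P)-K^\circ)\le C\lambda(K^\circ+\rho)$.
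\item[(iii)] For $\rho>0$ the kernel of $K_\rho(P)$ is spanned by a unit vector $\Psi_\rho(P)$, and $K_\rho(P)\ge b\rho$ on its orthogonal complement.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The function $E^{\rm f}(p)=\min_q\big(\frac12(p-q)^2+|q|\big)$ is convex and equals $p^2/2$ for $|p|\le1$. The case $\rho=\infty$ of \eqref{split} gives
\begin{equation}\label{crude}
(1-C\lambda)E^{\rm f}(p)-C\lambda\le E_\rho(p)\le(1+C\lambda)\,p^2/2+C\lambda .
\end{equation}
Thus $E_\rho(p)-p^2/2$ is bounded by $C\lambda$ on the unit ball. It is concave, being an infimum of affine functions, so it has Lipschitz constant $C\lambda$ on the smaller ball. This yields the second assertion for $|q|\le b$. For $|q|\ge b$ one uses \eqref{crude} and $E^{\rm f}(P-q)\ge P^2/2-|P||q|$.

(ii) The first inequality follows from (i). Inserting it into \eqref{split} gives $\pm(H_{\rho'}-H^\circ)\le C\lambda(K^\circ+\rho)$. Since $\inf\operatorname{sp}K^\circ=0$, we get $|E_{\rho'}-E_\rho|\le C\lambda\rho$, and the second inequality follows.

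(iii) For $\rho\ge\Lambda$ we have $K_\rho=\Hf-P\cdot\Pf+\frac12\Pf^2\ge3b\Hf$. Suppose the statement holds for some $\rho$, and take $\rho'=\rho/2$. Either $S=0$ or $S\ge\rho/2$. So $K^\circ$ has a simple eigenvalue $0$, and the rest of its spectrum lies in $[b\rho,\infty)$. By (ii) and the min--max principle, the statement holds for $\rho/2$.
\end{proof}

By \eqref{crude} we have $|P|<\beta$ on the range of $\chi(H)$. From now on $\rho'=0$, so that
\begin{equation}\label{Sbound}
2bS\le K^\circ\le2K+C\lambda\rho .
\end{equation}
The next lemma says that the excess energy is carried by photons of comparable or lower frequency, while the modes of higher frequency are close to their ground state.

\begin{lemma}\label{carry}
\begin{enumerate}
\item[(i)] Let $|P|\le\beta$, $0<\sigma\le1$ and $\rho=3\sigma/b$. For any unit vector in the spectral subspace $K\le\sigma$,
\[
\la K\ra\le\la S-P\cdot Q\ra+C\sigma\la S\ra+\delta_\lambda\,\sigma ,
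\]
where $\delta_\lambda$ is independent of $P$ and $\sigma$ and tends to $0$ with $\lambda$.
\item[(ii)] Let $|P|\le\beta+b$ and $0<\rho\le1$. Then $K_\rho(P)\one(|Q|\le1)\le CK^\circ$ and
\[
1-|\Psi_\rho(P)\ra\la\Psi_\rho(P)|\otimes1\le C(\lambda+K/\rho).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Lemma~\ref{gap}(ii), the operators $(1+K/\rho)^{-1}$ and $(1+K^\circ/\rho)^{-1}$ differ by at most $C\lambda$ in norm. Polynomial approximation gives $\|F(K/\rho)-F(K^\circ/\rho)\|\to0$ for $\lambda\to0$, uniformly in $P$ and $\rho$, for any fixed $F\in C_c([0,\infty))$. We choose $0\le F(s)\le s$ with $F(s)=s$ for $s\le b/3$ and $F(s)=0$ for $s\ge2b/3$. Then
\[
\la K\ra\le\la K^\circ\one(K^\circ\le2\sigma)\ra+\delta_\lambda\sigma .
\]
The operators $S$ and $Q$ commute with $K^\circ$ and may be treated as numbers. If $|Q|>b$, then $2\sigma\le C\sigma S$. If $|Q|\le b$, the condition $K^\circ\le2\sigma<b\rho$ forces $K_\rho(P-Q)=0$ and $S\le\sigma/b$. In this case
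\[
K^\circ=S+E_\rho(P-Q)-E_\rho(P)\le S-P\cdot Q+C(\sigma+\lambda)S .
\]
Since $S-P\cdot Q\ge0$, and $\la S\ra\le C\sigma$ by \eqref{Sbound}, the statement follows.

(ii) We have $K_\rho(P)=K^\circ-S+Q\cdot\pi^\circ+\frac12Q^2$ and $Q\cdot\pi^\circ\le|Q|(C+K^\circ)$. As $|Q|\le K^\circ/2b$, this gives the first inequality. For $|Q|>1$ one has $K^\circ\ge2b$. The second inequality therefore follows from the gap and \eqref{Sbound}.
\end{proof}

We show next that the velocity is almost sharp in states close to the mass shell. Stronger regularity properties of $E$ are known \cite{FP,AH}. The following statement suffices here and has a short proof in the required generality.

\begin{proposition}\label{flat}
The function $E$ is differentiable on $|P|\le\beta+b$. Its gradient $v$ is H\"older continuous with exponent $\frac12$, and $|v(P)-P|\le C\lambda$. For unit vectors $\ell\in\RR^3$ and $0<\sigma\le1$,
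\begin{equation}\label{flateq}
\pm\,\ell\cdot(\pi(P)-v(P))\le C\sigma^{1/3}(1+K(P)/\sigma).
\end{equation}
Moreover, $K(P+q)\le2K(P)+C|q|^{3/2}$ for small $q$.
\end{proposition}

\begin{proof}
Suppose that for some $\rho\le1$, some $v\in\RR^3$ and all $\ell$,
\begin{equation}\label{ind}
\pm\,\ell\cdot(\pi-v)\le M(1+K/\rho).
\end{equation}
This is true for $\rho=1$, $v=0$ and $M=C$. Evaluating \eqref{ind} on vectors without photons of frequency below $\rho$, we get $\pm\ell\cdot(\pi_\rho-v)\le2M(1+K_\rho/\rho)$. Hence $v_\rho=\la\Psi_\rho,\pi_\rho\Psi_\rho\ra$ satisfies $|v_\rho-v|\le2M$, and $\pm\ell\cdot(\pi_\rho-v_\rho)\le4M(1+K_\rho/\rho)$.

The expectation of $\pi_\rho-v_\rho$ in $\Psi_\rho$ vanishes, and $1\le K_\rho/b\rho$ on the complement of $\Psi_\rho$. We decompose vectors accordingly and apply the Schwarz inequality to the mixed terms. For any $0<\tau\le1$ this gives
\[
\pm\,\ell\cdot(\pi_\rho-v_\rho)\le CM\big(\tau+K_\rho/(\tau\rho)\big).
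\]
For $|Q|\le1$ we can replace $K_\rho$ by $CK^\circ$. For $|Q|>1$ the left side is at most $CK^\circ$, because $\pi_\rho=\pi^\circ+Q$. Furthermore, $\pi-\pi_\rho=-Q-\phi(G_<)$ is bounded in the form sense by $C(S+\rho)$. If $\lambda\le\tau^2$, relation \eqref{Sbound} thus yields
\[
\pm\,\ell\cdot(\pi-v_\rho)\le(C\tau M+C\rho)\big(1+K/(\tau^2\rho)\big),
\]
with $C$ independent of $\tau$. This is \eqref{ind} on the scale $\tau^2\rho$. We fix $\tau$ such that $C\tau\le\frac12\tau^{2/3}$ and iterate. On the scales $\rho=\tau^{2j}$ we obtain $M\le C\rho^{1/3}$, and the vectors $v$ converge at this rate to a limit $v(P)$. This proves \eqref{flateq}.

Taking $\sigma=(C|q|)^{3/2}$ gives $\pm q\cdot(\pi-v)\le K+C|q|^{3/2}$. Now
\[
H(P+q)=E(P)+q\cdot v+K+q\cdot(\pi-v)+q^2/2 .
\]
Hence $|E(P+q)-E(P)-q\cdot v(P)|\le C|q|^{3/2}$, uniformly in $P$. The remaining statements follow from these two relations and Lemma~\ref{gap}(i).
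\end{proof}

Returning to $\cH$, we consider the deviation from uniform motion,
\[
Y(t)=\int_0^t(\pi(s)-v(P))\,ds=x(t)-x-tv(P).
\]
It commutes with all functions of $P$.

\begin{lemma}\label{drift}
For $T\ge1$ and $\vp$ in the range of $\chi(H)$,
\[
\|(H+1)^{1/2}Y(t)\vp\|\le CT^{-1/8}(T+|t|)\big(\|\vp\|+T^{3/8}\|K^{1/2}\vp\|\big).
\]
\end{lemma}

\begin{proof}
Let $X=(K+\sigma)^{-1}(\pi-v)$. By \eqref{flateq}, $\|(K+1)^{1/2}X\one(K\le\sigma)\|\le C\sigma^{-2/3}$. Since $\pi-v=[K,X]+X(K+\sigma)$ and the commutator is a time derivative, we get
\[
\|(K+1)^{1/2}Y(t)\one(K\le\sigma)\|\le C\sigma^{1/3}(\sigma^{-1}+|t|).
\]
We apply this with $\sigma=T^{-1/2}$ to $\one(K\le T^{-1/2})\vp$. To the rest of $\vp$, whose norm is at most $T^{1/4}\|K^{1/2}\vp\|$, we apply it with $\sigma=1$.
\end{proof}

\section{Radiation}

We turn to the asymptotic photon field. The commutation relation
\begin{equation}\label{pull}
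a(k)H=(H+\om)a(k)-e^{-ikx}\big(g(k)+G(k)\cdot\pi\big)
\end{equation}
shows that $a_t(k)=e^{i\om t}e^{itH}a(k)e^{-itH}$ obeys the field equation
\begin{equation}\label{field}
\partial_ta_t(k)=ie^{i\om t}e^{-ikx(t)}\big(g(k)+G(k)\cdot\pi(t)\big).
\end{equation}
For a bounded real function $F$ of $x$ with bounded derivatives, the identity $[[H,F],F]=-|\nabla F|^2$ gives
\begin{equation}\label{ims}
\|\pi F\vp\|^2\le2\operatorname{Re}\la F^2\vp,H\vp\ra+\|(\nabla F)\vp\|^2 .
\end{equation}

Let $\cD$ be the space of all $\vp\in D(H)$ such that, for some $\beta'<1$, the norm of $\one(|x(t)|>\beta't)\vp$ decreases faster than any power as $t\to+\infty$. It is translation invariant. By \ref{A1}, its closure $\cG$ contains the range of $\chi(H)$.

\begin{lemma}\label{weyl}
\begin{enumerate}
\item[(i)] For $\sigma>0$ and $h\in\fh_{>\sigma}$, the strong limits $W_+(h)$ of $W_t(h)$ exist on $\cG$ and leave it invariant. There is a factorization $\cG=\cF_{>\sigma}\otimes\cG_\sigma$ with $W_+(h)=W(h)\otimes1$. The associated annihilation operators satisfy $a_+(h)\vp=\lim a_t(h)\vp$ for $\vp\in\cG\cap D(H)$.
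\item[(ii)] The energy and momentum of the factor $\cF_{>\sigma}$ converge for $\sigma\to0$ to selfadjoint operators $\Hr,\Prad$. These commute with each other and with $H,P$, and $|\Prad|\le\Hr$. The operators $\He=H-\Hr$ and $\Pe=P-\Prad$ commute with all $W_+(h)$ and satisfy $\He\ge E(\Pe)$.
\item[(iii)] The range of a non-zero projection on $\cG$ which commutes with all $W_+(h)$ contains, for every $\delta>0$, a non-zero vector with $\Hr\le\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Commuting $W(e^{-i\om t}h)$ through $H$ shifts the fields in $H$ by the functions $\pm2\operatorname{Im}\la h,e^{i\om(t-n\cdot x)}G\ra$ and $\pm2\operatorname{Im}\la h,e^{i\om(t-n\cdot x)}g\ra$. For $h\in\fd$ these are bounded. Integration by parts in $\om$ shows that they decrease rapidly in $t$ on $|x|\le\beta''t$ for any $\beta''<1$. By \eqref{ims}, $\partial_tW_t(h)\vp$ therefore decreases rapidly for $\vp\in\cD$. The limit $W_+(h)\vp$ lies in $\cD$, because $W_t(h)$ commutes with $x(t)$ and $HW_t(h)\vp$ stays bounded. The limits satisfy the Weyl relations and transform under $U(z)$ like a free field.

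The standard bounds $\|\phi(h)^j\vp\|\le C\|(1+\om^{-1/2})h\|^j\|(H+1)\vp\|$, $j=1,2$, hold uniformly in $t$ along the evolution. They extend the convergence to $\fh_{>\sigma}$, show that the limit is regular, and allow one to differentiate it with respect to $h$. They also give $\sum_i\|a_+(h_i)\vp\|^2\le\sigma^{-1}\sup_t\|\Hf^{1/2}e^{-itH}\vp\|^2$ for orthonormal $h_i\in\fh_{>\sigma}$. A regular representation of the Weyl relations in which these sums are bounded for a dense set of vectors is a multiple of the Fock representation \cite[Thm.~5.2.14]{BrRo}.

(ii) By covariance, $U(z)$ is the tensor product of the free translations on $\cF_{>\sigma}$ with a group on $\cG_\sigma$. The latter is the restriction of $U$ to $\Omega\otimes\cG_\sigma$, so its spectrum lies on or above the graph of $E\ge0$. Hence the energies $H^{\rm r}_\sigma$ of the factors $\cF_{>\sigma}$ are bounded by $H$. They increase as $\sigma\to0$, and their increments dominate those of the momenta. All these operators commute, so they converge pointwise in a joint spectral representation. The stated properties pass to the limit.

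(iii) The product of the projection with $\one(\Hr-H^{\rm r}_\sigma\le\delta)$ is a non-zero projection for small $\sigma$. It commutes with $W_+(h)$, $h\in\fh_{>\sigma}$, so its range contains a non-zero vector in $\Omega\otimes\cG_\sigma$.
\end{proof}

The same construction for $t\to-\infty$ yields the incoming operators $a_-(k)$ on the range of $\chi(H)$. Both $a_+(k)$ and $a_-(k)$ lower the energy by $\om$.

To localize radiation in spacetime we use its retarded time $u$. If $F(k)$ is a vector valued function, we put
\begin{equation}\label{hat}
\hat F(u,n)=\frac1{\sqrt{2\pi}}\int_0^\infty\om^{3/2}e^{-i\om u}F(\om n)\,d\om ,
\end{equation}
so that $\|\hat F\|^2=\int\|\hat F(u,n)\|^2du\,dn=\int\om\|F(k)\|^2dk$. We write $\ha_t\vp$ for the transform of $k\mapsto a_t(k)\vp$. Its squared norm is the field energy at time $t$. The vectors $\ha_\pm\vp$ are its weak limits, and $\|\ha_+\vp\|^2=\la\vp,\Hr\vp\ra$. The waves with $u>c$ are those which pass through the forward light cone with apex $(c,0)$.

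Functions of $\om\in\RR$ act on $L^2(du)$ as Fourier multipliers. We fix an even $\eta\in C_c^\infty((-2,2))$, $0\le\eta\le1$, which equals $1$ on $[-1,1]$, and put $\eta_\rho=\eta(\om/\rho)$ and $\eta_\infty=1$. Equation \eqref{field} becomes
\begin{equation}\label{hatfield}
\partial_t\,\eta_\rho\ha_t\vp=ie^{itH}\gamma_\rho(u-t+n\cdot x)\,(e_0+e(n)\cdot\pi)\,e^{-itH}\vp ,
\end{equation}
where $\gamma_\rho$ is the Fourier transform of $\lambda\om\xi\eta_\rho\one(\om>0)$. Plancherel's theorem and two integrations by parts give
\begin{equation}\label{gamma}
\Big(\int_{|s|\ge r}|\gamma_\rho(s)|^2ds\Big)^{1/2}\le C\lambda\min(\rho,\Lambda,1/r)^{3/2}.
\end{equation}

We need two forms of the Huygens principle. The first refers to the light cone with apex at the position of the electron. Let $\Pi_t=\one(u<t-n\cdot x(t))$, a projection on $L^2(du\,dn;\cH)$.

\begin{lemma}\label{huy1}
For $\vp\in\cH_*$, $\rho>0$ and $t\in\RR$,
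\[
\|\Pi_t\,\eta_\rho(\ha_+-\ha_t)\vp\|+\|(1-\Pi_t)\,\eta_\rho(\ha_--\ha_t)\vp\|\le C\lambda\rho^{1/2}\|\vp\| .
\]
\end{lemma}

\begin{proof}
By covariance we may take $t=0$. By \ref{A2} we may insert a factor $\chi(H)$ to the right of $\Pi_0$. We then integrate \eqref{hatfield} over the times $s>0$, splitting $\gamma_\rho$ according to whether its argument exceeds $(1-\beta)s$ in modulus.

By \eqref{gamma}, the outer part contributes at most $C\lambda\min(\rho,1/s)^{3/2}\|\vp\|$ to the integrand. For fixed $u$ and $n$, the inner part confines the electron to the half space $n\cdot x\ge\beta s-u$, whereas $\Pi_0$ confines it to $n\cdot x<-u$. Between the two stands $\chi(H)e^{isH}$. So, by \ref{A1}, this part contributes at most $C\lambda\min(\rho,\Lambda)^{3/2}(1+s)^{-2}\|\vp\|$. Integration gives the bound for the first term. The second is treated in the same way with $s<0$.
\end{proof}

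The second form refers to light cones with apex on the time axis. We put
\[
Z_t=\one\big(|x(t)|\le(\beta+b)t\big).
\]

\begin{lemma}\label{huy2}
Let $t\ge1$, $0<\rho\le\infty$ and $\vp=\chi(H)Z_t\vp'$ with $\|\vp'\|\le1$. Then
\begin{align*}
\|\one(u<bt)\,\eta_\rho(\ha_s-\ha_t)\vp\|&\le Ct^{-1/2},&&t\le s\le+\infty,\\
\|\one(u>3t)\,\eta_\rho(\ha_s-\ha_t)\vp\|&\le Ct^{-1/2},&&-\infty\le s\le t .
\end{align*}
\end{lemma}

\begin{proof}
By \ref{A1}, we may restrict the source in \eqref{hatfield} at time $r$ to $|x|\le(\beta+2b)t+\beta|r-t|$, with an error $C(t+|r-t|)^{-2}$. In this region $r-n\cdot x\ge2br$ if $r\ge t$, and $r-n\cdot x\le2t-4b(t-r)$ if $r\le t$. For the stated values of $u$, the argument of $\gamma_\rho$ therefore has modulus at least $b(t+|r-t|)$. It remains to integrate \eqref{gamma} over $r$.
\end{proof}

We can now show that an electron radiates all of its excess energy.

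\begin{proposition}\label{shell}
One has $\He=E(\Pe)$ on $\one(\He<\Sigma_*)\cG$. Consequently, on $\cH_*$,
\begin{equation}\label{KH}
K=\Hr+E(\Pe)-E(\Pe+\Prad),\qquad 2b\Hr\le K\le2\Hr .
\end{equation}
\end{proposition}

\begin{proof}
Otherwise the joint spectrum of $(\He,\Pe)$ contains a point $(\mathsf e,p)$ with $E(p)<\mathsf e<\Sigma_*$. Let $\sigma=2(\mathsf e-E(p))$ and $\rho=3\sigma/b$. By Lemma~\ref{weyl}(iii) there is a unit vector $\vp\in\cH_*$ with $\sigma/4\le K\le\sigma$ and $\Hr\le\lambda^2\sigma$. Lemma~\ref{carry}(i) gives $\|\eta_\rho\ha_t\vp\|^2\ge\sigma/C$ for all $t$. On the other hand, Lemma~\ref{huy1} gives
\[
\|\eta_\rho\ha_t\vp\|\le\|\ha_+\vp\|+\|(1-\Pi_t)\eta_\rho\ha_-\vp\|+C\lambda\sigma^{1/2}.
\]
The first term is at most $\lambda\sigma^{1/2}$. The function $\eta_\rho\ha_-\vp$ has values in $\cH_*\subset\cG$, and $\one(n\cdot x(t)\ge t-u)$ tends strongly to $0$ on $\cG$. So the second term vanishes for $t\to\infty$ by dominated convergence. This is a contradiction for small $\lambda$. The inequalities in \eqref{KH} follow from Lemma~\ref{gap}(i).
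\end{proof}

The space $\cH_+=\one(\He<\Sigma)\cG$ will be the range of $J_+$. It contains $\one(H<\Sigma)\cH$, and on it $\Pe$ takes its values in $B$.

\section{Restriction to light cones}

It will be enough to study states near the mass shell. Let $\kappa>0$ be small and let $p_0\in B$. We denote by $\cN$ the spectral subspace of $\one(\He<\Sigma_*)\cG$ on which $|\Pe-p_0|\le\kappa$ and $\Hr\le2\kappa$. For small $\kappa$ it lies in $\cH_*$. By \eqref{KH} we can choose an open interval around $E(p_0)$ and an open ball around $p_0$ such that, on the corresponding spectral subspace $\cO=\cO(p_0)$ of $(H,P)$,
\[
H<\Sigma,\qquad|\Pe-p_0|\le\kappa,\qquad\Hr\le\kappa .
\]
Lemma~\ref{weyl}(iii) has the following consequence, which we use repeatedly.
\begin{equation}\label{reduce}
\parbox{0.84\textwidth}{\it If a non-zero projection on $\cH_+$ commutes with $\Pe$ and all $W_+(h)$, then its range contains a non-zero vector of some $\cO(p_0)$.}
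\end{equation}
Indeed, one takes $p_0$ in the spectrum of $\Pe$ on this range and then a vector with $\Pe$ close to $p_0$ and $\Hr$ close to $0$.

Let $T$ be a large time and put
\[
\eps=10^{-3},\qquad\sigma_T=T^{-1+\eps}.
\]
A quantity is called negligible if it is $O(T^{-N})$ for every $N$, and $\simeq$ denotes equality up to negligible terms. Multipliers in $\om$ which vary on a scale of at least $\sigma_T$ have negligible matrix elements between sets of retarded times at a distance of order $T$.

We shall meet vectors $\Phi\in\cH_*\otimes\cF$, where all operators introduced so far act on the first factor. A bounded family of such vectors is said to be confined at time $t\ge T$ if $\Phi\simeq Z_t\Phi$. Then $\Phi\simeq\chi(H)Z_t\Phi$, so \ref{A1} and Lemma~\ref{huy2} apply to it.

The first step is a balance of energy. It says that radiation which leaves late must have arrived late, apart from a small fraction of the total.

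\begin{lemma}\label{balance}
Let $\delta>0$. If $\lambda$ and $\kappa$ are sufficiently small, $\sigma_T\le\kappa$, and $\Phi\in\cN\otimes\cF$ is confined at time $T$, then
\[
\|\one(u>7T/b)\,\ha_+\Phi\|^2\le C\|\one(u>3T)\,\ha_-\Phi\|^2+\delta\|\ha_+\Phi\|^2+O(\sigma_T).
\]
The conditions on $\lambda$ and $\kappa$ do not depend on $p_0$ or $\Phi$.
\end{lemma}

\begin{proof}
In this proof $\delta$ stands for numbers which tend to $0$ with $\lambda$ and $\kappa$. Let $\|\cdot\|_w$ be the norm of $L^2(du\,dn)$ with the weight $1-p_0\cdot n\in[4b,2]$.

Consider first a unit vector $\vp\in\cN\otimes\cF$ with $K\le\sigma$, where $\sigma_T\le\sigma\le C\kappa$. Put $\rho=3\sigma/b$ and $t=3T/b$. By \eqref{KH} and Lemmas~\ref{gap}(i) and \ref{carry}(i),
\begin{equation}\label{bal1}
\|\ha_+\vp\|_w^2=\la\Hr-p_0\cdot\Prad\ra\le\la K\ra+\delta\sigma\le\|\eta_\rho\ha_t\vp\|_w^2+2\delta\sigma .
\end{equation}
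Let $Z=\one(|x(t)|\le(1-2b)t)$. On its range $6T\le t-n\cdot x(t)\le2t$, whence
\[
1\le\one(u\le2t)\Pi_t+\one(u\ge6T)(1-\Pi_t)+(1-Z).
\]
We insert this into the last norm in \eqref{bal1}. By Lemma~\ref{huy1} we can replace $\ha_t$ by $\ha_+$ in the first resulting term and by $\ha_-$ in the second. As $\|\eta_\rho\ha_t\vp\|^2\le C\sigma$ by \eqref{Sbound}, the error is at most $C\lambda\sigma$. We then drop the projections $\Pi_t$ and $1-\Pi_t$. Since $\Hr\le\rho$, we have $\eta_\rho\ha_+\vp=\ha_+\vp$, and the first term can be subtracted from the left side of \eqref{bal1}. The result is
\begin{equation}\label{bal2}
\|\one(u>2t)\ha_+\vp\|^2\le C\|\one(u>5T)\ha_-\vp\|^2+C\|(1-Z)\ha_t\vp\|^2+\delta\sigma ,
\end{equation}
up to a uniformly negligible term which comes from removing $\eta_\rho$ in front of $\ha_-$.

To apply this to $\Phi$, choose $F\in C_c^\infty(\RR^4)$ with $\int|F|^2=1$ and put
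\[
\Phi_q=\sigma_T^{-2}F\big(((H,P)-q)/\sigma_T\big)\Phi,\qquad q\in\RR^4 .
\]
On each $\Phi_q$ the excess energy varies by at most $C\sigma_T$. So \eqref{bal2} holds for $\Phi_q$, with $\delta\sigma$ replaced by $\delta\la\Phi_q,(K+C\sigma_T)\Phi_q\ra$. We integrate over $q$. By \eqref{KH}, the last term gives at most $2\delta\|\ha_+\Phi\|^2+O(\sigma_T)$. For any bounded operator $X$ on $\cH_*\otimes\cF$, Plancherel's theorem gives
\[
\int\|X\Phi_q\|^2dq=\int\|XU(z)\Phi\|^2\,w_T(z)\,dz ,
\]
where $w_T$ is a probability density of negligible weight outside $|z|\le T$. A translation with $|z|\le T$ shifts $u$ by at most $2T$, and $2t+2T\le7T/b$. Finally, $(1-Z)U(z)\Phi$ is negligible for such $z$ by \ref{A1}. The same then holds for $(1-Z)\ha_tU(z)\Phi$, since $Z$ commutes with $\ha_t$ and hence $\|(1-Z)\ha_t\vp\|^2\le C\|(1-Z)\vp\|\,\|\vp\|$ on $\cH_*\otimes\cF$.
\end{proof}

The lemma is of little use for a fixed state, because the term $\delta\|\ha_+\Phi\|^2$ contains all radiation ever emitted. This is where we change the prehistory. We shall remove the outgoing photons which miss the light cone with apex $(bT,0)$, except for those of frequency below about $\sigma_T$.

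Let $\vartheta\ge0$ be a Schwartz function of integral $1$ whose Fourier transform has support in $[-1,1]$, and put
\[
\theta_c(u)=\int_{\sigma_T(u-c)}^\infty\vartheta(s)\,ds,\qquad\zeta=\eta_1-\eta_{\sigma_T}.
\]
The function $\theta_c$ is a smooth version of $\one(u<c)$, and multiplication by it changes frequencies by at most $\sigma_T$. Embedding $\fh$ in $L^2(\RR,d\om;L^2(dn))$ by $h\mapsto\om h$, we define on $\fh$
\[
m=\zeta\,\theta_{bT}\,\zeta,\qquad j_0=1-m,\qquad j_1=(1-j_0^2)^{1/2}.
\]
Then $0\le m\le1$, and $m$ acts only on the variable $\om$ and only on frequencies in $[\sigma_T,2]$. The map $j=(j_0,j_1):\fh\to\fh\oplus\fh$ is an isometry, and so is its second quantization $\Gamma(j):\cF\to\cF\otimes\cF$. The second factor receives the photons which are removed.

Applying $\Gamma(j)$ to the first factor of $\cG=\cF_{>\sigma_T}\otimes\cG_{\sigma_T}$ defines an isometry
\[
V:\cG\to\cG\otimes\cF ,
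\]
which depends on $T$ and commutes with $\He$ and $\Pe$. The same operation can be performed on the interacting field at a finite time,
\[
V_t=(e^{itH}e^{-it\Hf}\otimes1)\,\Gamma(j)\,e^{it\Hf}e^{-itH}.
\]
The removed photons never meet the electron again, so the two operations agree, cf.~\ref{A3}.

Under the transformation \eqref{hat}, $m$ becomes $\hat m=|\om|^{1/2}\zeta\theta_{bT}\zeta|\om|^{-1/2}$. It connects only comparable frequencies, so a dyadic decomposition gives $\|\hat m\|\le C$. Up to negligible operators, $\hat m$ equals $\zeta^2$ on $u<3bT/4$ and vanishes on $u>2bT$.

\begin{lemma}\label{erase}
Let $\psi\in\cO$ be confined at time $t\ge T$ and let $\Phi=V\psi$. Then $\Phi\in\cN\otimes\cF$, $\Phi\simeq V_t\psi$, and $\Phi$ is confined at time $t$. Moreover,
\[
\ha_+\Phi=V(1-\hat m)\ha_+\psi,\qquad\ha_t\Phi\simeq V_t(1-\hat m)\ha_t\psi .
\]
\end{lemma}

\begin{proof}
The operator $j_0$ at most doubles the frequency of a photon. Hence $V$ at most doubles $\Hr$, which gives $\Phi\in\cN\otimes\cF$. The relation $\Phi\simeq V_t\psi$ is \ref{A3}, and $V_t$ commutes with $x(t)$. The last two relations follow from $(a(h)\otimes1)\Gamma(j)=\Gamma(j)a(j_0h)$. For the second one we also use the Schwarz inequality $\|\ha_t\vp\|^2\le\|\vp\|\,\|\Hf e^{-itH}\vp\|$ with $\vp=\Phi-V_t\psi$, where the last factor is $O(1/\sigma_T)$.
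\end{proof}

We apply this construction to states which are initially well localized. The parameter $R$ in the following definition is needed only in the proof of Proposition~\ref{lebesgue}.

\begin{definition}\label{regular}
Let $R\ge1$ and $T_0=(R/\kappa)^{1/(1-\eps)}$. A vector $\psi\in\cO$ is regular on the scale $R$ if
\begin{enumerate}
\item[(a)] $\||x|^N\psi\|\lesssim R^{2N/3}$ for $N=0,1,2,\dots$,
\item[(b)] $\|a(k)\psi\|\lesssim R\,\om^{-1/2}$,
\item[(c)] $\|\one(u>t)\,\ha_0\psi\|^2\lesssim1/t$ for $t\ge T_0$,
\item[(d)] $\la\psi,K\psi\ra\lesssim1/R$.
\end{enumerate}
\end{definition}

From here on, the constants implicit in $\lesssim$ and $O(\cdot)$ may depend on $\kappa$ and on the constants in (a) to (d), but not on $R$ or $T$. The vectors which are regular on the scale $1$ form a dense subspace of $\cO$, cf.~\ref{A4}.

By (a) and \ref{A1}, a regular vector is confined at all times $t\ge T\ge T_0$. By (b) and \eqref{field}, and by (c) and Lemma~\ref{huy2}, it satisfies
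\begin{equation}\label{apriori}
\|a_t(k)\psi\|\lesssim t\,\om^{-1/2},\qquad\|\one(u>3t)\,\ha_s\psi\|^2\lesssim1/t,\qquad t\ge T_0,\ s\le t .
\end{equation}
We write $\Phi_T=V\psi$ and $\cE(T)=\|\one(u>T)\,\ha_+\psi\|^2$. The latter is the radiated energy which passes through the light cone with apex $(T,0)$.

\begin{theorem}\label{decay}
Let $\lambda$ and $\kappa$ be sufficiently small. For regular $\psi$ and $T\ge T_0$,
\[
\cE(T)\lesssim T^{-1+3\eps},\qquad\la\Phi_T,K\Phi_T\ra\lesssim T^{-1+3\eps}.
\]
\end{theorem}

\begin{proof}
We first estimate the radiation in $\Phi=\Phi_T$. Let $F=\ha_+\psi$ and $\theta=\theta_{bT/2}$. The frequencies of $F$ lie in $[0,\kappa]$, and $\zeta=1$ on $[2\sigma_T,1]$. Hence
\[
(1-\hat m)\theta F\simeq(1-\zeta^2)\theta F=(1-\zeta^2)\theta\,\eta_{3\sigma_T}F .
\]
Up to negligible terms, the norm of this vector is at most $\|\one(u<bT)\eta_{3\sigma_T}F\|$. By Lemma~\ref{huy2} and \eqref{apriori},
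\[
\|\one(u<bT)\eta_{3\sigma_T}F\|\le\|\eta_{3\sigma_T}\ha_T\psi\|+O(T^{-1/2})\lesssim T\sigma_T^{3/2}.
\]
The remaining part $(1-\theta)F$ is negligible on $u<bT/4$. Lemma~\ref{erase} therefore gives
\begin{equation}\label{rest}
\|\ha_+\Phi\|^2\le C\,\cE(bT/4)+O(T^{-1+3\eps}).
\end{equation}

Next we consider the incoming radiation. By Lemmas~\ref{huy2} and \ref{erase} and by \eqref{apriori},
\[
\|\one(u>3T)\ha_-\Phi\|\le\|\one(u>3T)\ha_T\psi\|+O(T^{-1/2})\lesssim T^{-1/2}.
\]
The late outgoing radiation is not affected by $V$, that is, $\|\one(u>7T/b)\ha_+\Phi\|^2\simeq\cE(7T/b)$. So Lemma~\ref{balance} yields
\[
\cE(7T/b)\le C\delta\,\cE(bT/4)+O(T^{-1+3\eps}),\qquad T\ge T_0,
\]
with $C$ independent of $\psi$. The ratio of the two arguments is $28/b^2$. We fix $\delta$ such that $28C\delta/b^2\le\frac12$. By (d) and \eqref{KH}, $\cE\lesssim1/R\lesssim T_0^{-1+\eps}$ for all arguments. Iteration shows that $T^{1-3\eps}\cE(T)$ is bounded for $T\ge bT_0/4$. The second statement now follows from \eqref{rest} and \eqref{KH}.
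\end{proof}

\section{Infrared clouds}

The states $\Phi_T$ contain the same very soft radiation as $\psi$, but they lie close to the mass shell. We use them to compute the cloud. Throughout this section $\psi$ is regular, $T\ge T_0$ and $\Phi=\Phi_T$. Theorem~\ref{decay}, Lemma~\ref{drift} and the H\"older continuity of $v$ give
\begin{equation}\label{near}
\|(H+1)^{1/2}Y(t)\Phi\|\lesssim T^{-1/8}(T+|t|),\qquad\|(v(P)-v(\Pe))\Phi\|^2\lesssim T^{-1+3\eps}.
\end{equation}
The vector $\Phi_T^\flat=\chi(H)Z_T\Phi_T$ differs negligibly from $\Phi_T$. By \ref{A1} it satisfies $\||x(t)|^N\Phi_T^\flat\|\lesssim T^N$ for $0\le t\le2T$.

\begin{lemma}\label{position}
One has $\|(x(T)-Tv(\Pe))\psi\|\lesssim T^{7/8}$ and $\|x\,\Phi_T^\flat\|\lesssim T^{7/8}$.
\end{lemma}

\begin{proof}
Put $y(t)=(x(t)-tv(\Pe))\psi$ and let $T\le t\le2T$. Since $[x,\chi(H)]$ is bounded, $x(t)\psi=\chi(H)Z_tx(t)\psi+O(1)$. In particular, $y(t)$ lies within $O(1)$ of $\cG$. We extend $V$ by zero on $\cG^\perp$. Then \ref{A3} gives
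\[
Vx(t)\psi=V_tx(t)\psi+O(1)=x(t)V_t\psi+O(1)=x(t)\Phi_T^\flat+O(1).
\]
The last step holds because $V_t\psi-\Phi_T^\flat$ is negligible and has polynomially bounded moments. By \eqref{near},
\[
Vy(t)=x\,\Phi_T^\flat+O(T^{7/8}).
\]
The first term does not depend on $t$. As $V$ is isometric on $\cG$, it follows that $\|y(t)-y(T)\|\lesssim T^{7/8}$ and $\|x\Phi_T^\flat\|\lesssim\|y(T)\|+T^{7/8}$. Finally,
\[
y(T_0)=x\psi+Y(T_0)\psi+T_0(v(P)-v(\Pe))\psi
\]
is $O(T_0^{7/8})$ by (a), (d) and Lemma~\ref{drift}. Summation over dyadic intervals completes the proof.
\end{proof}

We now consider frequencies of the order of $1/T$. Put
\[
\rho_0=T^{-1-\eps},\qquad\rho_1=T^{-1+4\eps},\qquad\nu=\om-k\cdot v(P).
\]
At these frequencies the current of the electron is that of a uniformly moving charge.

\begin{lemma}\label{current}
Let $\om\le2\rho_1$ and $0\le s\le T^{1+6\eps}$.
\begin{enumerate}
\item[(i)] $\|(e^{-ikx(s)}-e^{-isk\cdot v(P)})F(P)\Phi\|\lesssim T^{-1/8+20\eps}\|F\|_{C^{1/2}}$ for H\"older continuous $F$.
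\item[(ii)] $\big\|\big(a_s(k)-a_T(k)-(e^{i\nu s}-e^{i\nu T})f_P(k)\big)\Phi\big\|\lesssim\om^{-1/2}\,T^{7/8+26\eps}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\partial_re^{-ikx(r)}=-ie^{-ikx(r)}(k\cdot\pi(r)-k^2/2)$ and $\pi(r)-v(P)=\partial_rY(r)$. Let $F_r$ be functions of $P$ with $|F_r|\le1$ and $|\partial_rF_r|\le\om$. Integration by parts and \eqref{near} give
\begin{equation}\label{ibp}
\Big\|\int_0^se^{-ikx(r)}F_r(P)\,(\pi(r)-v(P))\Phi\,dr\Big\|\lesssim(1+\om s)\,T^{7/8+6\eps}\lesssim T^{7/8+16\eps}.
\end{equation}

(i) Let $\|F\|_{C^{1/2}}\le1$. We differentiate $e^{-ikx(r)}e^{i(r-s)k\cdot v(P)}F(P)\Phi$ with respect to $r$ and integrate from $0$ to $s$. With $F_1=e^{-isk\cdot v}F$, relation \eqref{ibp} shows that
\[
e^{-ikx(s)}F(P)\Phi=e^{-ikx}F_1(P)\Phi+O(T^{-1/8+20\eps}).
\]
Now $e^{-ikx}F_1(P)=F_1(P+k)e^{-ikx}$. Omitting $e^{-ikx}$ costs $O(\rho_1T^{7/8})$ by Lemma~\ref{position}. Omitting the shift by $k$ costs $O(\om^{1/2}(1+\om s))$.

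(ii) In \eqref{field} we write $\pi=v(P)+(\pi-v(P))$ and integrate from $T$ to $s$. The second part is covered by \eqref{ibp}. In the first we apply (i) and use
\[
i\int_T^se^{i\nu r}dr\,(g+G\cdot v)=(e^{i\nu s}-e^{i\nu T})f_P .\qedhere
\]
\end{proof}

\begin{proposition}\label{soft}
For large $T$,
\[
\int_{\rho_0/2\le\om\le\rho_1}\big\|\big(a_+(k)-a_T(k)+e^{i\nu T}f_P(k)\big)\Phi\big\|^2dk\lesssim T^{-\eps}.
\]
\end{proposition}

\begin{proof}
Let $t=T^{1+6\eps}$ and $\zeta'=\eta_{\rho_1}-\eta_{\rho_0/4}$. Let $\hat f_s$ be the transform \eqref{hat} of $k\mapsto\zeta'e^{i\nu s}f_P(k)\Phi$. As $\zeta'=1$ and $\om\ge\rho_0/2$ on the domain of integration, it suffices to show that
\[
\Delta=\zeta'(\ha_+-\ha_T)\Phi+\hat f_T
\]
satisfies $\|\Delta\|^2\lesssim T^{-1-2\eps}$. The function $\om^{3/2}\zeta'f_P$ is smooth on the scale $\rho_0$. So $\hat f_s$ decreases rapidly on the scale $1/\rho_0$ away from $u=(1-n\cdot v)s$, a point in $[3bs,2s]$. Note that $\rho_0t=T^{5\eps}$.

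On $u\ge bt$ the function $\hat f_T$ is therefore negligible. By Lemma~\ref{erase}, Theorem~\ref{decay} and \eqref{apriori}, the squared norms of the other two terms are there $O(t^{-1+3\eps})$ and $O(t^{-1})$.

On $u<bt$ we use Lemma~\ref{current}(ii), which gives
\[
\Delta=\zeta'(\ha_+-\ha_t)\Phi+\hat f_t+O(\rho_1^{3/2}\,T^{7/8+26\eps}).
\]
In this region the first term is $O(t^{-1/2})$ by Lemma~\ref{huy2}, and the second is negligible. The third is $O(T^{-5/8+32\eps})$. Since $t^{-1+3\eps}\le T^{-1-2\eps}$, all contributions obey the required bound.
\end{proof}

On $\cH_+$ the operators
\[
\widetilde W(h)=e^{2i\operatorname{Re}\la h,f_{\Pe}\ra}\,W_+(h),\qquad h\in\fd,
\]
again satisfy the Weyl relations. Their annihilation operators are $\tilde a(k)=a_+(k)+f_{\Pe}(k)$.

\begin{theorem}\label{cloud}
The representation $\widetilde W$ is a multiple of the Fock representation. Thus $\cH_+=\cF\otimes\cK$, where $\widetilde W(h)=W(h)\otimes1$ and $\Pe$ acts on $\cK$. For regular $\psi$,
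\begin{equation}\label{number}
\lim_{\rho\to0}\int_{\om\le\rho}\|\tilde a(k)\psi\|^2dk=0 .
\end{equation}
\end{theorem}

\begin{proof}
We apply Proposition~\ref{soft} on the shell $\rho_0/2\le\om\le\rho_0$, where $m$ does not act. By Lemma~\ref{erase} and \eqref{apriori}, the integral of $\|a_T(k)\Phi\|^2$ over the shell is $O(\rho_0^2T^2)=O(T^{-2\eps})$. The integral of $|f_P|^2$ over it is bounded, and $e^{i\nu T}=1+O(T^{-\eps})$. By \eqref{near} we may replace $f_P$ by $f_{\Pe}$. Finally, $\tilde a(k)\Phi=V\tilde a(k)\psi$ on the shell. So the integral of $\|\tilde a(k)\psi\|^2$ over the shell is $O(T^{-\eps})=O(\rho_0^{\eps/2})$. Summation over dyadic shells proves \eqref{number}.

Let $\Gamma_\rho$ be the projection onto the vectors annihilated by $\tilde a(k)$ for all $\om\le\rho$. Then $\|(1-\Gamma_\rho)\psi\|^2$ is bounded by the integral in \eqref{number}. As $\rho\to0$, the $\Gamma_\rho$ increase to a projection which commutes with $\Pe$ and all $W_+(h)$ and acts as the identity on every $\cO(p_0)$. By \eqref{reduce} it is the identity on $\cH_+$. For the modes with $\om>\rho$ the function $f_p$ is square integrable, so $\widetilde W$ is a multiple of the Fock representation there. Hence the range of each $\Gamma_\rho$ is contained in the subspace generated by the vacua of $\widetilde W$, and this subspace is all of $\cH_+$.
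\end{proof}

\section{Completeness}

It remains to show that $\cK$ is the state space of a single particle with momentum $\Pe$. We first determine the spectral type of $\Pe$. The method, approximation by densities with controlled derivatives, is familiar from probability theory, cf.~\cite{DR}.

\begin{proposition}\label{lebesgue}
The spectral measure of $\Pe$ on $\cH_+$ is equivalent to Lebesgue measure on $B$.
\end{proposition}

\begin{proof}
Let $\psi$ be regular and let $\mu$ be the distribution of $\Pe$ in $\psi$. It is also the distribution of $\Pe$ in every $\Phi_T$. Let $\mu_T(P)=\|\Phi_T^\flat(P)\|^2$ be the density of the total momentum in $\Phi_T^\flat$. Since $x=i\nabla_P$ and $|P-\Pe|\le\Hr$, Lemma~\ref{position} and Theorem~\ref{decay} give
\begin{equation}\label{dens}
\|\nabla\mu_T\|_1\lesssim T^{7/8},\qquad\Big|\int F\,d(\mu_T-\mu)\Big|\lesssim T^{-1+3\eps}\big(\|F\|_\infty+\|\nabla F\|_\infty\big).
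\end{equation}
We convolve $\mu_T$ and $\mu_{2T}$ with a smooth probability density of width $T^{-15/16}$. By the first bound this changes them by $O(T^{-1/16})$ in $L^1$. By the second, the convolutions differ by $O(T^{-1/16+3\eps})$ in $L^1$. So $\mu_T$ converges in $L^1$ along $T=2^jT_0$, and its limit is $\mu$. Hence $\mu$ is absolutely continuous. By \eqref{reduce}, $\Pe$ has no singular spectrum.

The density $\mu_0$ of the total momentum in $\psi$ itself obeys \eqref{dens} with $T=T_0$, by (a) and (d). The same argument therefore gives
\begin{equation}\label{close}
\|\mu-\mu_0\|_1\lesssim T_0^{-1/16+3\eps}.
\end{equation}
Suppose that $\one(\Pe\in N)=0$ for a set $N\subset B$ of positive measure, and let $p_0\in N$ be a point of density. By \ref{A5} there are vectors, regular on arbitrarily large scales $R$ with fixed constants, for which $\|\mu_0-|h_R|^2\|_1\to0$. Here $h_R(P)=R\,h(R^{2/3}(P-p_0))$ for a fixed $h\in C_c^\infty$ of norm $1$. As $\int_N|h_R|^2\to1$, relation \eqref{close} implies $\mu(N)\to1$. This is a contradiction.
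\end{proof}

The multiplicity is determined by an overlap argument. We show that, at time $T$ and for given total momentum, all vectors $\Phi_T$ are close to one and the same ray.

\begin{proposition}\label{simple}
The joint spectrum of $\Pe$ on $\cK$ is simple.
\end{proposition}

\begin{proof}
Let $\psi$ be regular on the scale $1$ and $\Phi=\Phi_T$. We examine $e^{-iTH}\Phi$ in the fibre representation, using the factorization $\cF=\cF_{>\rho_1}\otimes\cF_{(\rho_0,\rho_1]}\otimes\cF_{(0,\rho_0]}$.

In the first factor, the weight of the complement of $\Psi_{\rho_1}(P)$ is at most $C\lambda\|\psi\|^2+O(T^{-\eps})$, by Lemma~\ref{carry}(ii) and Theorem~\ref{decay}. In the last factor we may replace $\Phi$ by $V_T\psi$. By \eqref{apriori}, the weight of the complement of the vacuum is then $O(\rho_0^2T^2)=O(T^{-2\eps})$.

For the middle factor, write $\approx$ for equality up to terms which tend to zero in $L^2(dk)$ on $\rho_0<\om\le\rho_1$. We have $a_+(\cdot)\Phi=Vj_0a_+(\cdot)\psi$, and $j_0$ is a contraction which changes frequencies by at most $\sigma_T$. So \eqref{number} gives $a_+(k)\Phi\approx-(j_0f_{\Pe})(k)\Phi$.

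The cloud is a product, $f_p(k)=\alpha(n,p)\,r(\om)$, where $\alpha$ is a smooth function of $v(p)$ and $r=\lambda\om^{-3/2}\xi$. Hence $j_0f_p=\alpha(n,p)\,(j_0r)(\om)$. On the present range of frequencies, the squared norms of $r$ and $j_0r$ are $O(\log T)$. By \eqref{near} we may thus replace $\Pe$ by $P$, and Proposition~\ref{soft} gives
\[
a_T(k)\Phi\approx F(k,P)\Phi,\qquad F=\alpha(n,P)\,(e^{i\nu T}r-j_0r).
\]
The annihilation operator in the fibres at time $T$ is $e^{-i\om T}e^{ikx(T)}a_T(k)$. Lemma~\ref{current}(i), with $-k$ in place of $k$, shows that
\[
e^{-i\om T}e^{ikx(T)}a_T(k)\Phi\approx e^{-i\nu T}F(k,P)\Phi .
\]
So, up to a weight tending to zero, the middle factor is in the coherent state with amplitude $e^{-i\nu T}F(\cdot,P)$.

The three vectors thus found do not depend on $\psi$. Let $\Theta_T$ be the projection onto their tensor product, conjugated with $e^{iTH}$. It commutes with $P$, has rank one in each fibre with $|P|<\beta$, and satisfies
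\begin{equation}\label{overlap}
\liminf_{T\to\infty}\|\Theta_TV\psi\|^2\ge(1-C\lambda)\|\psi\|^2 .
\end{equation}
By density this holds for all $\psi\in\cO$.

Suppose that the spectrum is not simple. Then the commutant of $\Pe$ on $\cK$ contains a copy of the $2\times2$ matrices, with unit $X_0$ and Pauli matrices $X_1,X_2,X_3$. As operators on $\cH_+$ they commute with $\Pe$ and all $W_+(h)$, and hence with $H$, $P$ and $V$. We extend them by zero to $\cH$. By \eqref{reduce} there is a unit vector $\psi=X_0\psi$ in some $\cO$. All $X_i\psi$ are then unit vectors in $\cO$.

Let $\Xi$ be a unit vector and $\vp$ any vector in the same fibre. The functional $X\mapsto\la\Xi,X\vp\ra$ on the $2\times2$ matrices has the form $\operatorname{tr}(DX)$, where the trace norm of $D$ is at most $\|\vp\|$. Hence $\sum_i|\la\Xi,X_i\vp\ra|^2=2\operatorname{tr}D^*D\le2\|\vp\|^2$. Integrating over $P$ and summing over a basis of the auxiliary Fock space, we obtain
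\[
\sum_{i=0}^3\|\Theta_TVX_i\psi\|^2\le2 .
\]
By \eqref{overlap}, the lower limit of the left side is at least $4(1-C\lambda)$. This is impossible for small $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The statement on $E$ is contained in Proposition~\ref{flat}. By Propositions~\ref{lebesgue} and \ref{simple} we can identify $\cK$ with $L^2(B)$ such that $\Pe$ is multiplication by $p$. Theorem~\ref{cloud} then provides a unitary $J_+:L^2(B;\cF)\to\cH_+$ with property (i). Property (iii) follows from $H=E(\Pe)+\Hr$, $P=\Pe+\Prad$ and the definition of $\Hr$ and $\Prad$. Property (iv) holds since $\He\le H$.

To prove (ii), let $A_t$ and $A$ be corresponding components of $x(t)/t$ and $v(\Pe)$. For regular $\psi$ and non-real $z$, Lemma~\ref{position} gives $(A_t-z)^{-1}(A-z)\psi\to\psi$. The vectors $(A-z)\psi$ are dense in $\cO$, so $(A_t-z)^{-1}\to(A-z)^{-1}$ strongly on $\cO$. The limits leave $\cO$ invariant. Hence products of resolvents converge as well, and $F(x(t)/t)\to F(v(\Pe))$ on $\cO$ by the Stone--Weierstrass theorem. As $W_t(h)$ commutes with $x(t)$, the convergence extends to the spaces $W_+(h)\cO(p_0)$. These are total in $\cH_+$ by \eqref{reduce}.
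\end{proof}

\noindent\textbf{Remark.} Properties (i) and (iii) determine the identification of $\cH_+$ with $L^2(B;\cF)$ up to a phase factor depending only on $p$. Thus the outgoing radiation field and the asymptotic momentum of the electron form an irreducible set of observables on $\cH_+$.

\section{Concluding remarks}

We have shown that the picture of Bloch and Nordsieck accounts for all states of a weakly coupled electron below the given energy. The number of photons, which diverges in these states, did not have to be controlled in advance. Its place was taken by the excess energy in a late light cone. The finiteness of the number of photons relative to the cloud came out at the end, as a consequence of the decay of this energy.

The rate of decay matters. A photon of frequency $\om$ carries so little energy that a decay like $T^{-\gamma}$ excludes its emission only after times of order $\om^{-1/\gamma}$. It is because $\gamma$ is close to $1$ that the remaining interval of time can be bridged by the approximation of uniform motion. A rate better than $1/T$ is not to be expected, since the transform \eqref{hat} of the cloud itself decreases like $1/u$.

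The theorem concerns one spinless electron and a smooth ultraviolet cutoff, and the admissible coupling depends on the distance of $\Sigma$ from the Cherenkov threshold. Weak coupling was used for the gap in Sect.~3, for the energy estimates in Sects.~4 and 5, and for the overlap in Sect.~7. We make no statement about strong coupling, about spin, or about several electrons, where long range forces between the particles come into play.

\appendix
\section{Appendix}

We prove here the estimates on propagation and the existence of regular vectors which were used in the main text.

\subsection*{Propagation of the electron}

The first statement is a maximal velocity bound with rapidly decreasing tails, cf.~\cite{FGS} for an earlier bound on the velocity. We reduce it to the finite speed of propagation of a wave equation, following \cite{CGT}.

\begin{fact}\label{A1}
Let $X,X'\subset\RR^3$ be Borel sets at a distance $r\ge\beta|t|$, and let $\vp=\chi(H)e^{-itH}\one_{X'}\vp'$. Then, for every $N$,
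\[
\|\one_X(\Hf+1)\vp\|+\|\one_X(\Hf+1)^{1/2}\pi\vp\|\le C_N(1+r)^{-N}\|\vp'\| .
\]
\end{fact}

\begin{proof}
Write $H=\frac12\pi^2+L(x)$, where $L(x)\ge0$ acts on $\cF$. For a solution of $\ddot w+2Hw=0$ with data in $D(H)$, consider the density
\[
\|\dot w(x)\|^2+\|(\pi w)(x)\|^2+2\la w(x),L(x)w(x)\ra .
\]
It obeys a continuity equation whose current has modulus at most $2\|\dot w(x)\|\,\|(\pi w)(x)\|$, and this does not exceed the density. By the usual energy argument, $\cos(s\sqrt{2H})$ enlarges supports in $x$ by at most $|s|$. Now
\[
\chi(H)e^{-itH}=\int c_t(s)\cos(s\sqrt{2H})\,ds,\qquad c_t(s)=\frac1{2\pi}\int\chi(z^2/2)\,e^{isz-itz^2/2}\,dz .
\]
On the support of the last integrand $|z|\le\beta_0$ for some $\beta_0<\beta$. Let $\beta_0<\beta_1<\beta$. For $|s|\ge\beta_1|t|$ the phase is not stationary, and $|c_t(s)|\le C_N(1+|s|)^{-N}$. For large $r$ it follows that $\vp$ is $O(r^{-N})$ on the neighbourhood of $X$ of radius $2$. The same applies to $H\vp$.

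Let $F$ be a smooth function with bounded derivatives which equals $1$ on $X$ and vanishes at distances above $1$ from it. By \eqref{ims}, $(H+1)F\vp=F(H+1)\vp-i\nabla F\cdot\pi\vp-\frac12(\Delta F)\vp$ is $O(r^{-N})$. The operators $\Hf+1$ and $(\Hf+1)^{1/2}\pi$ are local in $x$ and bounded relative to $H$. This proves the statement for large $r$, and for bounded $r$ it follows from the relative bounds alone.
\end{proof}

\begin{fact}\label{A2}
For $\vp\in\cH_*$ and all $t$, one has $\|(1-\chi(H))\,\eta_\rho\ha_t\vp\|\le C\lambda\min(\rho,\Lambda)^{3/2}\|\vp\|$.
\end{fact}

\begin{proof}
It suffices to consider $t=0$. Let $X:\cH_*\to L^2(dk;\cH)$ be the bounded operator $\om^{1/2}\eta_\rho(1-\chi(H))a(k)$. By \eqref{pull}, the operator $X_1=(H+\om)X-XH$ has norm at most $C\lambda\min(\rho,\Lambda)^{3/2}$. On the range of $X$ one has $H+\om\ge\Sigma_*+1/C$, and on its domain $H\le\Sigma_*$. Hence $X=\int_0^\infty e^{-s(H+\om)}X_1e^{sH}ds$ and $\|X\|\le C\|X_1\|$.
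\end{proof}

\subsection*{Removal of radiation}

\begin{fact}\label{A3}
For every $N$ there is a constant $C_N$ such that, for all large $T$ and all $t\ge T$,
\[
\|(V-V_t)\chi(H)Z_t\|\le C_Nt^{-N}.
\]
\end{fact}

\begin{proof}
In the interaction picture the coupling functions at time $s$ are $G_{s,x}=e^{i\om(s-n\cdot x)}G$ and similarly $g_{s,x}$. Let $D$ and $D_0$ be the field operators on $\cF\otimes\cF$ with the test functions $(-m,j_1)G_{s,x}$ and $(-m,j_1)g_{s,x}$. For any $h$ one has $\|(-m,j_1)h\|^2=2\la h,mh\ra$.

The function $\zeta G_{s,x}$ decreases rapidly on the scale $1/\sigma_T$ away from $u=s-n\cdot x$, and $\theta_{bT}$ does so for $u>bT$. Also $\sigma_Ts\ge s^\eps$ for $s\ge T$. The norms of the test functions are therefore bounded, and they are $O(s^{-N})$ for $|x|\le(1-2b)s$, uniformly in $T\le s$.

With $\pi$ taken in the interaction picture, $\Gamma(j)\pi=(\pi-D)\Gamma(j)$. Moreover $\pi\cdot D=D\cdot\pi$, because $G$ is transversal and $m$ is selfadjoint. The commutator of the interaction picture Hamiltonian with $\Gamma(j)$ is thus
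\[
D\cdot\Gamma(j)\pi+(\tfrac12D^2+D_0)\Gamma(j).
\]
The fields $D$ and $D_0$ involve only frequencies above $\sigma_T$. The number of such photons is preserved by $\Gamma(j)$ and bounded by $\Hf/\sigma_T\le s\Hf$. Hence \ref{A1} shows that $\partial_sV_s\chi(H)Z_t=O(s^{-N})$ for $s\ge t$. It remains to prove that $V_s\to V$ strongly on $\cG$, for fixed $T$.

For $\vp\in\cD$, equation \eqref{field} and the same estimate on the test functions show that $m^{1/2}a_s(\cdot)\vp$ converges in $L^2(dk;\cH)$. Since $\cD$ is a core for $H$ on $\cG$, this extends to $\vp\in\cG\cap D(H)$. The limit is $m^{1/2}a_+(\cdot)\vp$. If in addition $\vp\in\Omega\otimes\cG_{\sigma_T}$, the limit vanishes. Using $1-\Gamma(1-m)\le d\Gamma(m)$, we then get
\[
\|V_s\vp-\vp\otimes\Omega\|^2\le2\|m^{1/2}a_s(\cdot)\vp\|^2\to0 .
\]
So $V_s\vp\to V\vp$ for these vectors. Finally, $V_sW_s(h)=(W_s(j_0h)\otimes W(j_1h))V_s$ for $h\in\fh_{>\sigma_T}$, and $V$ obeys the same relation with $W_+$ in place of $W_s$. The convergence therefore extends to the total set of vectors $W_+(h)\vp$.
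\end{proof}

\subsection*{Regular vectors}

Recall that $\cO$ is defined by an interval of energies and a ball of momenta. In the next two statements $\chi_0\in C_c^\infty$ has its support in this interval.

\begin{fact}\label{A4}
Let $h\in C_c^\infty$ have its support in the ball, with $\|\partial^lh\|_2\lesssim R^{2l/3}$ for all $l$. Let $\Psi\in D(H(0))$ be a unit vector. Suppose that $\om\mapsto\om^{3/2}a(\om n)\Psi$ vanishes outside an interval $[\om_0,\om_1]$ with $1/R\lesssim\om_0$ and $\om_1\lesssim1$, and that it is smooth on this interval with $l$-th derivative $O(R^l)$, uniformly in $n$. Then
\[
\psi(P)=h(P)\,\chi_0(H(P))\,\Psi
\]
satisfies (a), (b) and (c) of Definition~\ref{regular}. The vectors which are regular on the scale $1$ are dense in $\cO$.
\end{fact}

\begin{proof}
By the Helffer--Sj\"ostrand formula, $\chi_0(H(P))$ is smooth in $P$ in the operator norm. As $x=i\nabla_P$, this gives (a). The operator $a(k)$ maps the fibre $P+k$ to the fibre $P$, and \eqref{pull} gives
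\[
a(k)(z-H(P+k))^{-1}=(z-H(P)-\om)^{-1}\big(a(k)-(g+G\cdot\pi(P))(z-H(P+k))^{-1}\big).
\]
Inserting this into the same formula yields
\[
(a(k)\psi)(P)=h(P+k)\big(\chi_0(H(P)+\om)\,a(k)\Psi+\om^{-1/2}\xi(\om)\,X(P,\om,n)\Psi\big).
\]
Here $X$ is a bounded operator which is smooth in $P$ and $\om\ge0$, uniformly in $n$. This proves (b).

It also shows that $\om\mapsto\om^{3/2}a(\om n)\psi$ has bounded support and is smooth up to the three points $0,\om_0,\om_1$, with $l$-th derivative $O(R^l)$. Integrating by parts $l$ times, we find $\|(\ha_0\psi)(u,n)\|\lesssim1/u+(R/u)^l$ for $u\ge R$. For $u\ge T_0$ one has $R/u\le u^{-\eps}$, so (c) follows with $l=1/\eps$.

For $R=1$ condition (d) is automatic. We may then take any $h$, any $\chi_0$, and any $\Psi$ describing finitely many photons with wave functions in $\fd$. The resulting vectors are total in $\cO$.
\end{proof}

\begin{fact}\label{A5}
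Let $h\in C_c^\infty(\RR^3)$ have norm $1$, put $h_R(P)=R\,h(R^{2/3}(P-p_0))$, and let $\chi_0=1$ near $E(p_0)$. For large $R$, the vectors
\[
\psi_R(P)=h_R(P)\,\chi_0(H(P))\,\big(\Psi_{1/R}(p_0)\otimes\Omega\big)
\]
are regular on the scale $R$, with constants independent of $R$. The difference between their momentum density and $|h_R|^2$ tends to zero in $L^1$.
\end{fact}

\begin{proof}
Put $\rho=1/R$ and $\Psi=\Psi_\rho(p_0)\otimes\Omega$. Then $a(k)\Psi$ vanishes unless $\rho<\om<\Lambda$. In that range the eigenvalue equation and the analogue of \eqref{pull} give
\[
a(k)\Psi_\rho(p_0)=\big(H_\rho(p_0-k)+\om-E_\rho(p_0)\big)^{-1}\big(g+G\cdot\pi_\rho(p_0)\big)\Psi_\rho(p_0).
\]
By Lemma~\ref{gap}(i), the resolvent and its product with $\pi_\rho(p_0-k)$ are bounded by $C/\om$. Each derivative with respect to $\om$ therefore costs a factor $O(1/\om)=O(R)$, and \ref{A4} applies.

By Lemma~\ref{gap}(ii), $\la\Psi,K(p_0)\Psi\ra\le C/R$. By Proposition~\ref{flat}, $K(P)\le2K(p_0)+O(1/R)$ on the support of $h_R$. This proves (d). It also shows that $\chi_0(H)$ changes the vector $h_R\Psi$ by $O(R^{-1/2})$, which gives the last statement.
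\end{proof}

\end{document}
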